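\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\q}{\mathfrak q}
\newcommand{\br}{\mathbf r}
\newcommand{\bk}{\mathbf k}
\newcommand{\T}{\mathcal T}
\newcommand{\dd}{\mathrm d}
\newcommand{\fp}{\operatorname{fp}\!\int}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\bp}{\bar\partial}

\begin{document}

\begin{center}
{\LARGE\bf Corrections to scaling to all orders for the magnetic susceptibility of the square lattice Ising model}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
\medskip

We establish the complete asymptotic expansion of the zero-field susceptibility of the isotropic square lattice Ising model at its critical point, in the form conjectured by Orrick, Nickel, Guttmann and Perk in 2001. With $\tau$ the reduced temperature, the expansion has two parts. The first is $|\tau|^{-7/4}$ times a power series, with no logarithms. The second is a series in $\tau^q\ln^p|\tau|$, $p^2\le q$, with the same coefficients on both sides of the transition. At any non-zero wave vector, and so for the antiferromagnet, only the second part occurs. We also compute the first part through relative order $\tau^6$. This proves the rational coefficients that had been inferred from series analysis, shows that the Aharony--Fisher scaling form fails at order $\tau^4$, and expresses the coefficient of $\tau^6$ as an integral of the Painlev\'e~III scaling function. The proof rests on a steepest descent analysis of the form factor series along each ray, combined with a separating scale whose arbitrariness determines the possible exponents.

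\tableofcontents

\section{Introduction}

The renormalisation group predicts that the leading power law at a critical point is followed by an infinite series of corrections \cite{Weg}. The planar Ising model is the natural place to test this prediction. Its free energy and spontaneous magnetisation are known in closed form. Its susceptibility $\chi$ is not: it is the sum over the lattice of the two-point function, which is itself an infinite series of multiple integrals, the form factor series \cite{WMTB}.

The two divergent terms of $\chi$, of orders $|\tau|^{-7/4}$ and $|\tau|^{-3/4}$, were computed in \cite{BMW,WMTB}, and the scaling limit of the correlation functions was constructed rigorously in \cite{PT}. The constant term and the term $\tau\ln|\tau|$ were evaluated by Kong, Au-Yang and Perk \cite{KAP}, and the first lattice corrections to the scaling function are discussed in \cite{AYP}. Aharony and Fisher \cite{AF} proposed that the whole singular part is accounted for by two non-linear scaling fields. On the basis of series with more than three hundred terms, Orrick, Nickel, Guttmann and Perk \cite[(1.15)--(1.18)]{ONGP} conjectured instead that
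\begin{equation}\label{conj}
\chi\;\sim\;\mathrm{const}_\pm\,|\tau|^{-7/4}F_\pm(\tau)\;+\;\sum_{q\ge0}\sum_{p=0}^{\lfloor\sqrt q\rfloor}b_{p,q}\,\tau^q\ln^p|\tau| ,
\end{equation}
where $\pm$ refers to the side of the transition and $F_\pm$ is a power series free of logarithms, which starts as
\begin{equation}\label{F}
F_\pm=1+\frac{\tau}{2}+\frac{5\tau^2}{8}+\frac{3\tau^3}{16}-\frac{23\tau^4}{384}-\frac{35\tau^5}{768}+O(\tau^6).
\end{equation}
They also conjectured that only the second sum is present at the antiferromagnetic point. The Aharony--Fisher form would give $-11/192$ for the coefficient of $\tau^4$. The discrepancy was interpreted in terms of irrelevant operators in \cite{CHPV}, and the numerical analysis was carried much further in \cite{CGNP}. To our knowledge, neither the existence of the expansion \eqref{conj} nor the value $-23/384$ has been proved. The difficulty is that distances of all sizes, from the lattice spacing to the correlation length, contribute to the corrections. Moreover, at short distances the $n$-particle term of the series grows like the $n$-th power of a logarithm, so that the correct exponents appear only after summation over $n$.

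In this work we prove \eqref{conj} and \eqref{F}. The proof shares two features with the method by which Kozlowski \cite{Koz} extracted the asymptotics of correlation functions in the XXZ chain. There, one works directly on the form factor series and moves the contours, for each ray, to steepest descent paths. The region where the series is singular is cut off at an auxiliary scale. The correlation function does not depend on this scale, which may therefore be tied to the large parameter. We use such a contour shift for the angular dependence of the Ising series, and our scale is placed in position space. Beyond the scale, the series yields all corrections to the scaling function. Below it, we use a finite Pfaffian. Rough polynomial bounds suffice in both regions, because the independence of $\chi$ from the scale forces $\chi$ to satisfy approximate linear recurrences, and these fix the form of its expansion.

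Several other ingredients have precedents. The pattern $p^2\le q$ at fixed separation was observed in \cite{ONGP}, where the $b_{p,q}$ were obtained numerically from short-distance expansions. That two overlapping expansions produce two families of exponents is the principle behind matched asymptotics and the push-forward theorem of \cite{Mel}. The scaling form factor series, with higher conserved charges inserted, is a sinh-Gordon tau function \cite{BB}, and the identities of Subsection \ref{ss:first} are loop equations of a kind familiar from matrix models. We prove what we need of all this. The results taken from the literature are the form factor series \eqref{ff}, its elliptic parameterisation \eqref{unif}, and the Pfaffian formula \eqref{mpw}.

The paper is organised in the following way. Section \ref{s:main} introduces the model, states the main result and recalls the form factor series. Section \ref{s:short} expands the two-point function at short distances. Section \ref{s:long} contains the steepest descent analysis. Section \ref{s:sum} carries out the sum over the lattice and computes the amplitudes. Section \ref{s:concl} concludes. An appendix collects a computation on the Pfaffian kernel and a lemma on approximate recurrences.

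\section{The susceptibility and its form factor expansion}\label{s:main}

\subsection{The model}

Consider the Ising model on $\mathbb Z^2$ with unit nearest neighbour coupling, zero field and inverse temperature $\beta$. Set
\[
s=\sinh2\beta,\qquad \tau=\tfrac12\,(s^{-1}-s).
\]
The critical point is $\tau=0$. Throughout, the label $\pm$ is the sign of $\tau$, so that $+$ refers to high temperatures. We put $\delta_+=0$ and $\delta_-=1$.

Let $C(\br)=\langle\sigma_{\mathbf 0}\sigma_{\br}\rangle$, $\br=(M,N)$, be the two-point function in infinite volume. The squared spontaneous magnetisation is $\mathcal M^2=\delta_\pm|1-s^{-4}|^{1/4}$. The susceptibility at wave vector $\bk$, divided by $\beta$, is
\[
\chi(\bk)=\sum_{\br\in\mathbb Z^2}e^{i\bk\cdot\br}\big(C(\br)-\mathcal M^2\big).
\]
Thus $\chi(\mathbf 0)$ is the susceptibility in \eqref{conj}. For $\tau>0$, $\chi(\pi,\pi)$ is the susceptibility of the antiferromagnet.

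\subsection{The scaling functions}

Given rapidities $\theta_1,\dots,\theta_n$, write
\[
P_m=\sum_{j=1}^ne^{m\theta_j}\quad(m\in\mathbb Z),\qquad E=\sum_{j=1}^n\cosh\theta_j .
\]
Let $\mathbb N_+=\{1,3,5,\dots\}$ and $\mathbb N_-=\{0,2,4,\dots\}$. For a polynomial $O$ in the $P_m$ and $\operatorname{Re}t>0$, define
\begin{equation}\label{br}
[O]_\pm(t)=\sum_{n\in\mathbb N_\pm}\frac1{n!}\int_{\mathbb R^n}O\;e^{-tP_1-\bar tP_{-1}}\prod_{i<j}\tanh^2\frac{\theta_i-\theta_j}{2}\;\frac{\dd^n\theta}{(2\pi)^n}.
\end{equation}
Subsection \ref{ss:paths} shows that the series converges and extends it to $t\in\mathbb C^*$. The radial functions $\T_\pm=[1]_\pm$ are the scaling functions of \cite{WMTB}, which are expressed there through a Painlev\'e~III transcendent.

A \emph{cut-off} is a smooth, compactly supported, real function $\eta$ on $[0,\infty)$ that equals $1$ near $0$. We write $\bar\eta=1-\eta$. Let $\mathscr N$ be the space of functions of $y$ that have a complete asymptotic expansion as $y\to0^+$ in terms $y^a\ln^py$ with $a\in\frac34+\mathbb Z$, finitely many below each order. A function $\Phi$ on $\mathbb C^*$ has \emph{finite part} $\fp\Phi=c$ if, for every cut-off, there is $\nu\in\mathscr N$ such that
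\[
\int_{\mathbb C}\bar\eta(|t|/y)\,\Phi(t)\,\dd^2t=c+\nu(y)+o(1)\qquad(y\to0^+).
\]
Here $\dd^2t$ is Lebesgue measure. The constant $c$ is unique. We shall see that
\begin{equation}\label{mw}
m_\pm=\int_{\mathbb C}(\T_\pm-\delta_\pm)\,\dd^2t>0\qquad\text{and}\qquad w_\pm=\fp[P_3P_{-3}]_\pm
\end{equation}
are well defined.

\subsection{Main result: the asymptotic expansion of the susceptibility}

The symbol $\sim$ means that, for every $K\in\frac12+\mathbb N$, keeping the terms whose power of $|\tau|$ is below $K$ leaves an error $O(|\tau|^K)$.

\begin{theorem}\label{main}
\begin{itemize}
\item[(i)] There are real numbers $a_j^\pm$ and $b_{p,q}$, the latter independent of the sign of $\tau$, such that as $\tau\to0^\pm$
\begin{equation}\label{eq:main}
\chi(\mathbf 0)\;\sim\;2\sqrt2\,m_\pm\;s^{-1/2}\,|\tau|^{-7/4}\sum_{j\ge0}a_j^\pm\,\tau^{2j}\;+\;\sum_{q\ge0}\sum_{p=0}^{\lfloor\sqrt q\rfloor}b_{p,q}\,\tau^q\ln^p|\tau| .
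\end{equation}
\item[(ii)] The first coefficients are
\[
a_0^\pm=1,\qquad a_1^\pm=\frac12,\qquad a_2^\pm=-\frac1{12},\qquad a_3^\pm=\frac{647}{15360}-\frac{7}{23040}\,\frac{w_\pm}{m_\pm}.
\]
\item[(iii)] For each fixed $\bk\notin2\pi\mathbb Z^2$ there are real numbers $b_{p,q}(\bk)$ such that, as $\tau\to0$ from either side,
\[
\chi(\bk)\;\sim\;\sum_{q\ge0}\sum_{p=0}^{\lfloor\sqrt q\rfloor}b_{p,q}(\bk)\,\tau^q\ln^p|\tau| .
\]
\end{itemize}
\end{theorem}

Some comments on these formulae are in order.
\begin{itemize}
\item The function $F_\pm$ of \eqref{conj} is $s^{-1/2}\sum_ja_j^\pm\tau^{2j}$. Since $s^{-1}=\tau+\sqrt{1+\tau^2}$, part (ii) gives \eqref{F}. In particular the Aharony--Fisher form is false.
\item The evenness of $s^{1/2}F_\pm$ was found numerically in \cite{ONGP,CGNP}. Those works also record the coefficient of $\tau^6$, but only as a decimal number. By \eqref{Omega}, $w_\pm$ is the finite part integral of an explicit differential expression in $\T_\pm$.
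\item Proposition \ref{p:amp} expresses all the amplitudes of the scaling part as finite part integrals.
\end{itemize}

\subsection{The form factor series}

For $\tau\ne0$ and $N\ge0$ one has \cite{WMTB,PT,Yam,Pal} (see also \cite[\S3.1]{ONGP} and \cite[Appendix A]{TW})
\begin{equation}\label{ff}
C(\br)=|1-s^{-4}|^{1/4}\;\Xi_\pm(\br),\qquad
\Xi_\pm(\br)=\sum_{n\in\mathbb N_\pm}\frac1{n!}\int_{[-\pi,\pi]^n}\prod_{i<j}\frac{\sin^2\frac{\phi_i-\phi_j}2}{\sinh^2\frac{\gamma_i+\gamma_j}2}\prod_{j=1}^n\frac{e^{iM\phi_j-N\gamma_j}\,\dd\phi_j}{2\pi\sinh\gamma_j},
\end{equation}
where $\gamma_j>0$ and $\cosh\gamma_j=s+s^{-1}-\cos\phi_j$.

Let $\mathsf K,\mathsf K'$ be the complete elliptic integrals of modulus $\varkappa=\min(s^2,s^{-2})$. Put $L=\pi\mathsf K/\mathsf K'$, $\q=e^{-2L}$ and
\begin{equation}\label{h}
h(\theta)=\sqrt\varkappa\,\operatorname{sn}\Big(\frac{\mathsf K'\theta}{\pi}\Big)=\tanh\frac\theta2\;\prod_{l\ge1}\tanh\Big(lL+\frac\theta2\Big)\tanh\Big(lL-\frac\theta2\Big).
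\end{equation}
The two expressions agree because they have the same periods, zeros and poles, are positive on $(0,2L)$, and both satisfy $h(\theta+i\pi)=1/h(\theta)$. The elliptic substitution \cite[(3.3), (3.4), (3.12), (3.19)]{ONGP} maps $\theta\in[-L,L]$ onto $\phi\in[-\pi,\pi]$, with
\begin{equation}\label{unif}
e^{-(\gamma\pm i\phi)/2}=h\Big(L-\theta\mp\frac{i\pi}4\Big),\qquad \frac{\dd\phi}{\sinh\gamma}=2h'(0)\,\dd\theta,\qquad \frac{\sin^2\frac{\phi_i-\phi_j}2}{\sinh^2\frac{\gamma_i+\gamma_j}2}=h^2(\theta_i-\theta_j).
\end{equation}
In terms of theta constants, $\sqrt\varkappa=\vartheta_4(\q^{1/2})/\vartheta_3(\q^{1/2})$. Landen's transformation then gives
\begin{equation}\label{tauq}
\tau^2=\frac{\vartheta_2^4(\q)}{\vartheta_4^4(\q)}=16\q\,\big(1+8\q+44\q^2+192\q^3+\cdots\big).
\end{equation}
Our small parameter will be
\[
\eps=\operatorname{sgn}(\tau)\,\frac{\sqrt{8\q}}{1-\q}=\frac{\tau}{\sqrt2}+O(\tau^3),\qquad x=|\eps| .
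\]
By \eqref{tauq}, $\eps$ is an odd holomorphic function of $\tau$ near $0$, and $\q=\eps^2/8+\cdots$ is holomorphic in $\eps^2$. Furthermore
\begin{equation}\label{rho}
|1-s^{-4}|^{1/4}=\rho\,x^{1/4},\qquad \rho=s^{-1/2}\Big(4\sqrt{1+\tau^2}\;\frac{\tau}{\eps}\Big)^{1/4},
\end{equation}
where $\rho$ is holomorphic and non-zero near $\eps=0$. From now on $x$ is small. Constants denoted $c$ or $C$, and those implied by $O$, do not depend on $\eps$ or $\br$ unless the contrary is stated.

\section{The two-point function at short distances}\label{s:short}

\subsection{The Pfaffian representation}

Let $v=\tanh\beta$ and
\[
A(\bk)=\begin{pmatrix}0&1+ve^{ik_1}&-1&-1\\-1-ve^{-ik_1}&0&1&-1\\1&-1&0&1+ve^{ik_2}\\1&1&-1-ve^{-ik_2}&0\end{pmatrix}=A_0+vA_1(\bk),
\]
where $A_0$ and $A_1$ do not depend on $v$. With $\xi_a=2\sin(k_a/2)$ and $\mu=\sqrt2\,(s^{-1/2}-s^{1/2})$,
\begin{equation}\label{detA}
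\det A=v(1-v^2)\,(\mu^2+\xi_1^2+\xi_2^2).
\end{equation}
Both $v$ and $\mu/\eps$ are holomorphic in $\eps$ and positive at $\eps=0$. Define a real antisymmetric kernel on $\mathbb Z^2\times\{1,2,3,4\}$ by
\begin{equation}\label{Q}
\mathcal Q(\br,d;\br',d')=\int_{[-\pi,\pi]^2}e^{i\bk\cdot(\br-\br')}\big[(1-v^2)A^{-1}-vA_1\big]_{dd'}(\bk)\,\frac{\dd^2k}{(2\pi)^2}.
\end{equation}
The horizontal bond $\{\br,\br+\mathbf e_1\}$ carries the two indices $(\br,1)$ and $(\br+\mathbf e_1,2)$. The vertical bond $\{\br,\br+\mathbf e_2\}$ carries $(\br,3)$ and $(\br+\mathbf e_2,4)$.

For $M,N\ge0$ and $R=M+N\ge1$, let $\mathcal Q_{\br}$ be the $2R\times2R$ restriction of $\mathcal Q$ to the bonds of the path that runs straight from $(0,0)$ to $(M,0)$ and then to $(M,N)$. The formula of Montroll, Potts and Ward \cite{MPW}, \cite[Ch.~VIII]{MW} states that, for $\tau\neq0$,
\begin{equation}\label{mpw}
C(\br)^2=\det\mathcal Q_{\br}.
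\end{equation}
The restriction of $\mathcal Q$ to all the bonds of one horizontal or vertical line is an orthogonal matrix. This classical fact is checked in Appendix \ref{app:orth}.

\subsection{The expansion in powers and logarithms}

\begin{prop}\label{p:short}
Let $R=\max(1,|M|+|N|)$. There are constants $c,\nu>0$ and numbers $c_{p,q}(\br)$ such that, for every $Q\ge1$ and both signs of $\eps$,
\[
\Big|\,\frac{C(\br)}{\rho}-\sum_{q<Q}\sum_{p=0}^{\lfloor\sqrt q\rfloor}c_{p,q}(\br)\,\eps^q\ln^px\,\Big|\le C_Q\,R^{\nu}\big(R^4x|\ln x|\big)^Q
\]
whenever $0<x\le c$ and $R^4x|\ln x|\le c$.
\end{prop}

\begin{proof}
The case $\br=\mathbf 0$ is trivial, and by symmetry we may take $M,N\ge0$. Label the indices of $\mathcal Q_{\br}$ by $(\br_i,d_i)$, $1\le i\le2R$.

\medskip\noindent$\bullet$ \emph{The logarithmic part of the kernel.}
Split the integral \eqref{Q} according to whether $\xi_1^2+\xi_2^2\le1$. The outer part and the term $vA_1$ are holomorphic and bounded for small $\eps$. By \eqref{detA}, what remains of the entry $(i,j)$ is $\int_0^1H(u)(u+\mu^2)^{-1}\dd u$. Here $H(u)$ is the mean, over $\xi=\sqrt u\,(\cos\varphi,\sin\varphi)$, of
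\begin{equation}\label{Hint}
\frac{e^{i\bk\cdot(\br_i-\br_j)}\,(\adj A)_{d_id_j}}{4\pi v\,\sqrt{1-\xi_1^2/4}\,\sqrt{1-\xi_2^2/4}} .
\end{equation}
The function $H$ is holomorphic in $|u|<4$ and in $\eps$. It is $O(1)$ for $u\in[0,1]$ and for $|u|\le R^{-2}$. Write
\[
\int_0^1\frac{H(u)\,\dd u}{u+\mu^2}=H(-\mu^2)\ln\frac{1+\mu^2}{\mu^2}+\int_0^1\frac{H(u)-H(-\mu^2)}{u+\mu^2}\,\dd u .
\]
For complex $|\mu|\le1/(2R)$, the last integrand is $O(\min(R^2,1/u))$. Hence
\[
\mathcal Q_{\br}=\mathcal A(\eps)+\mathcal B(\eps)\ln x,\qquad \mathcal B_{ij}=-2H(-\mu^2),
\]
where $\mathcal A$ and $\mathcal B$ are holomorphic in $|\eps|\le c/R$, with entries $O(R)$. Such a decomposition is unique, so both matrices are antisymmetric.

At $\bk=\mathbf 0$ and $\eps=0$, the matrix $A$ is antisymmetric and singular. Its rank is therefore at most $2$, and $\adj A=0$ there. Thus $A^{-1}=O(1/|\bk|)$ uniformly in small real $\eps$. By dominated convergence $\mathcal Q$ is continuous at $\eps=0$. It follows that $\mathcal B(0)=0$ and that $\mathcal A(0)$ is the critical value of $\mathcal Q_{\br}$. Since $C(\br)\ge v^R$ by Griffiths' inequality, the continuous function $\Pf\mathcal Q_{\br}$ does not vanish near $\eps=0$. By \eqref{mpw}, we can therefore order the indices so that $C(\br)=\Pf\mathcal Q_{\br}$ for both signs of $\eps$.

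\medskip\noindent$\bullet$ \emph{A polynomial bound.}
At $\eps=0$ the symbol in \eqref{Q} is smooth away from $\bk=\mathbf 0$, and its derivatives of order $l$ are $O(|\bk|^{-1-l})$. Cut the integral smoothly at $|\bk|\approx|\br-\br'|^{-1}$ and integrate by parts twice in the outer region. This shows that the critical kernel is $O\big((1+|\br-\br'|)^{-1}\big)$.

In any row of $\mathcal A(0)$, the entries that lie on the same leg of the path as the row index have squares summing to at most $1$, by orthogonality. The entries joining different legs have squares summing to at most $C\sum_{a,b\le R}(1+a+b)^{-2}$ in total. Hence the Hilbert--Schmidt norm satisfies
\[
\|\mathcal A(0)\|^2\le2R+C\ln(2R).
\]
Introduce an independent complex variable $z$ and put $Z=\mathcal A(\eps)+z\,\mathcal B(\eps)/\eps$. By the Schwarz lemma, the entries of $Z-\mathcal A(0)$ are $O(R^2(|\eps|+|z|))$. On the bidisc $|\eps|,|z|\le cR^{-4}$ we therefore have $\|Z-\mathcal A(0)\|\le C/R$, and so $\|Z\|^2\le2R+C\ln(2R)$. The inequality of arithmetic and geometric means gives
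\[
|\det Z|^2\le\Big(\frac{\|Z\|^2}{2R}\Big)^{2R}\le e^{\|Z\|^2-2R}\le(2R)^C .
\]
Thus $\rho^{-1}\Pf Z$ is holomorphic and $O(R^\nu)$ on the bidisc. Write its Taylor series as $\sum_{p\le q}c_{p,q}(\br)\eps^{q-p}z^p$ and set $z=\eps\ln x$. Cauchy's estimates give the stated bound, except that $p$ ranges over $0\le p\le q$.

\medskip\noindent$\bullet$ \emph{The condition $p^2\le q$.}
Here $\br$ is fixed and constants may depend on it. The coefficient of $\ell^p$ in $\Pf(\mathcal A+\ell\mathcal B)$ is a linear combination, with holomorphic coefficients, of the Pfaffians of the principal $2p\times2p$ submatrices of $\mathcal B$. It is enough to show that the $2p\times2p$ minors of $\mathcal B$ are $O(|\mu|^{2p^2})$.

Parameterise the cone $\mu^2+\xi_1^2+\xi_2^2=0$ by
\[
\xi_1+i\xi_2=iz_1^2,\qquad \xi_1-i\xi_2=iz_2^2,\qquad \mu=z_1z_2 .
\]
Then $\adj A$ is a matrix of rank at most one over the factorial ring $\mathbb C\{z_1,z_2\}$, and it is even under $(z_1,z_2)\mapsto(-z_1,-z_2)$. Divide a non-zero column by the greatest common divisor of its entries, and call the result $f$. Then $\adj A=fg^{\mathsf T}$ with $g$ holomorphic. The reflected vector $f^*=f(-z_1,-z_2)$ is proportional to $f$ and also has coprime entries. So $f^*=\lambda f$, where $\lambda$ is a unit and $\lambda(0)=\pm1$. Replacing $f$ by its unit multiple $f+\lambda(0)f^*$, we may assume that $f$ is even or odd. Then $g$ has the same parity.

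Consequently, on the cone, \eqref{Hint} is a product $F_iG_j$ of holomorphic germs, all of one parity. The number $H(-\mu^2)$ is the mean of this product over $z_1=\sqrt\mu\,\zeta$, $z_2=\sqrt\mu/\zeta$, $|\zeta|=1$. Since $z_1^az_2^b=\mu^{(a+b)/2}\zeta^{a-b}$, the coefficients $F_{i,m}$ and $G_{j,m}$ of $\zeta^m$ are bounded by $C(C|\mu|)^{|m|/2}$, and only one parity of $m$ occurs. We have
\[
\mathcal B_{ij}=-2\sum_mF_{i,m}\,G_{j,-m}.
\]
By the Cauchy--Binet formula, a $2p\times2p$ minor is a sum over sets of $2p$ distinct integers $m$ of equal parity, of terms bounded by $C(C|\mu|)^{\sum|m|}$. For any such set, $\sum|m|\ge2p^2$. This gives the required order of vanishing.
\end{proof}

\section{The steepest descent analysis of the form factor series}\label{s:long}

\subsection{The steepest descent paths}\label{ss:paths}

For $n\ge1$ one has $E\ge1$ and $|P_m|\le(2E)^{|m|}$ for $m\neq 0$. Also $\int_{\mathbb R}e^{-r\cosh\theta}\dd\theta=2K_0(r)$, where the Bessel function satisfies $K_0(r)\le C+\max(0,\ln r^{-1})$. Hence, for $l\ge0$ and $r>0$,
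\begin{equation}\label{mom}
\sum_{n\ge1}\frac1{n!}\int_{\mathbb R^n}E^l\,e^{-rE/2}\,\frac{\dd^n\theta}{(2\pi)^n}\le C_l\,r^{-l}e^{-r/8}\,e^{K_0(r/4)/\pi}\le C_l'\,r^{-l-1}e^{-r/9}.
\end{equation}
The loss caused by the sum over $n$ is one power of $r$, whatever the value of $l$. In particular \eqref{br} converges and may be differentiated termwise.

Let $t=re^{i\omega}$ with $|\omega|<\pi/2$. The phase $te^\theta+\bar te^{-\theta}$ has its saddle point at $\theta=-i\omega$, and its steepest descent path is $\mathbb R-i\omega$. We move all the rapidities to this path simultaneously. Their differences stay real, so no pole of the hyperbolic tangents is met. For a monomial this gives
\begin{equation}\label{spin}
\Big[\prod_aP_{m_a}\Big]_\pm(re^{i\omega})=e^{-i\omega\sum_am_a}\,\Big[\prod_aP_{m_a}\Big]_\pm(r).
\end{equation}
We use \eqref{spin} to define $[O]_\pm$ on all of $\mathbb C^*$, and we allow the coefficients of $O$ to be polynomials in $t,\bar t$. With $\partial=\partial_t$ and $\bp=\partial_{\bar t}$, one has
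\begin{equation}\label{der}
[P_1O]=-\partial[O],\qquad [P_{-1}O]=-\bp[O]
\end{equation}
when $O$ does not depend on $t$. By \eqref{spin} and \eqref{mom}, $\T_\pm-\delta_\pm$ is radial, positive and integrable. So $m_\pm$ is finite and positive.

\subsection{A rewriting of the series}

Attach to $\br=(M,N)$ the scaled position
\[
t=x\,(N-iM),\qquad |t|=x|\br| .
\]
In the sums below, $m$ runs over the odd positive integers. Insert $\ln\tanh(y/2)=-2\sum_me^{-my}/m$ in \eqref{h}. For $|\operatorname{Re}\theta|<L$ in the first formula, and $|\operatorname{Re}\theta|<2L$ in the second, we obtain
\[
-\ln h(L-\theta)=4\sum_m\frac{\q^{m/2}\cosh m\theta}{m(1-\q^m)},\qquad \ln\frac{h(\theta)}{\tanh(\theta/2)}=-4\sum_m\frac{\q^{m}\cosh m\theta}{m(1-\q^m)} .
\]
The second expression equals $\ln(2h'(0))$ at $\theta=0$, and $\sum_{i,j}\cosh m(\theta_i-\theta_j)=P_mP_{-m}$. Therefore, by \eqref{unif}, $\Xi_\pm(\br)$ is given by the right-hand side of \eqref{br} with $\mathbb R^n$ replaced by $(-L,L)^n$ and with $O=e^{-V}$, where
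\begin{equation}\label{V}
V=\sum_{m\ge3}\alpha_m\,(t_mP_m+\bar t_mP_{-m})+\sum_{m\ge1}\kappa_m\,P_mP_{-m},\qquad
\alpha_m=\frac{\q^{(m-1)/2}(1-\q)}{m(1-\q^m)},\qquad \kappa_m=\frac{4\q^m}{m(1-\q^m)} .
\end{equation}
Here $t_m$ equals $t,\,-\bar t,\,-t,\,\bar t$ for $m\equiv1,3,5,7 \pmod 8$ respectively.

At fixed $t$ and fixed rapidities, $V$ is holomorphic in $x^2$ near $0$ and vanishes at $x=0$. Expand $e^{-V}=\sum_{j\ge0}x^{2j}Y_j$. Each $Y_j$ is a polynomial in $t$, $\bar t$ and the $P_{\pm m}$. Set
\[
\Phi_j^\pm=[Y_j]_\pm,\qquad\text{so that}\qquad\Phi_0^\pm=\T_\pm .
\]
Assign charge $1$ to $t$, charge $-1$ to $\bar t$ and charge $-m$ to $P_m$. Every monomial in \eqref{V} has a charge divisible by $4$. By \eqref{spin}, $\Phi_j^\pm(it)=\Phi_j^\pm(t)$.

\subsection{The expansion along a ray}

\begin{prop}\label{p:long}
For all $J\ge1$ and $\br\ne\mathbf 0$,
\begin{equation}\label{long}
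\Big|\,\Xi_\pm(\br)-\sum_{j<J}x^{2j}\Phi_j^\pm(t)\Big|\le C_J\,|\br|^{-2J}\,|t|^{-1}e^{-|t|/9}.
\end{equation}
Moreover, for $a,b\ge0$ and $t\in\mathbb C^*$,
\begin{equation}\label{symb}
\big|\partial^a\bp^{\,b}\big(\Phi_j^\pm-\delta_{j0}\delta_\pm\big)\big|\le C_{j,a,b}\,|t|^{-2j-a-b-1}e^{-|t|/9}.
\end{equation}
\end{prop}

\begin{proof}
Both $\Xi_\pm$ and $\Phi_j^\pm$ are invariant under quarter turns. We may thus assume that $|\arg t|\le\pi/4$, so that $|e^{-tP_1-\bar tP_{-1}}|\le e^{-\sqrt2|t|E}$. The term $n=0$ cancels in both estimates, so let $n\ge1$.

Since $|P_{\pm m}|\le(2E)^m$, there is an absolute constant $\epsilon_0\in(0,1)$ such that $V$ is holomorphic for complex $|x|\le\epsilon_0/E$, with $|V|\le1+|t|E/2$ there. Cauchy's estimates give
\begin{equation}\label{Y}
|Y_j|\le C_jE^{2j}e^{|t|E/2},\qquad \Big|e^{-V}-\sum_{j<J}x^{2j}Y_j\Big|\le C_J(xE)^{2J}e^{|t|E/2}\quad\text{if}\quad xE\le\epsilon_0/2 .
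\end{equation}
The condition $xE\le\epsilon_0/2$ implies $e^{|\theta_j|}\le2E<\q^{-1/2}$, that is, $|\theta_j|<L$ for all $j$.

Now let $xE>\epsilon_0/2$. For real $y$,
\[
-\ln\Big|\tanh\frac{y\pm i\pi/4}{2}\Big|^2=\ln\frac{\cosh y+2^{-1/2}}{\cosh y-2^{-1/2}}\ge\sqrt2\,e^{-|y|}.
\]
Apply this to the factors of \eqref{h} in the first formula of \eqref{unif}, and keep only those with $y=L\pm\theta$. We get $\gamma\ge\sqrt{8\q}\cosh\theta=(1-\q)\,x\cosh\theta$ for $|\theta|\le L$. In addition $|h|\le1$ on $\mathbb R$ and $0<2h'(0)\le1$. So the exact integrand, extended by zero outside $(-L,L)^n$, has modulus at most
\begin{equation}\label{exact}
e^{-(1-\q)xNE}\le e^{-|t|E/2}.
\end{equation}
In the present range $(xE)^{2j}\le C_J(xE)^{2J}$ for $0\le j<J$. By \eqref{exact} and the first bound in \eqref{Y}, the exact and the approximate integrands are each at most $C_J(xE)^{2J}e^{-|t|E/2}$.

Their difference thus obeys this bound on all of $\mathbb R^n$, and \eqref{mom} gives \eqref{long}.

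For \eqref{symb}, let $t$ and $\bar t$ vary independently in discs of radius $1/E$. The above bounds on $Y_je^{-tP_1-\bar tP_{-1}}$ change only by a constant factor. Each derivative therefore costs a factor $O(E)$, and \eqref{mom} applies again.
\end{proof}

The bounds \eqref{exact} and \eqref{mom} also show that the series defining $\chi(\bk)$ converges locally uniformly for small $\eps\ne0$. Its sum is therefore continuous in $\eps$.

\section{Summation over the lattice}\label{s:sum}

\subsection{The separating scale}

Fix $\bk$, and let $X_\pm(x)$ be the value of $\chi(\bk)/\rho$ at $\eps=\pm x$. Fix a cut-off $\eta$ and define
\[
g_j^\pm(y)=\int_{\mathbb C}\big(\bar\eta(|t|/y)\,\Phi_j^\pm(t)-\delta_{j0}\delta_\pm\big)\,\dd^2t,\qquad
B_{p,q}(\Lambda)=\sum_{\br}e^{i\bk\cdot\br}\,\eta(|\br|/\Lambda)\,c_{p,q}(\br).
\]
Put $\iota=1$ if $\bk\in2\pi\mathbb Z^2$, and $\iota=0$ otherwise.

\begin{prop}\label{p:master}
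Let $K>0$. For all sufficiently large $Q$ and $J$,
\begin{equation}\label{master}
X_\pm(x)=\sum_{q<Q}\sum_{p=0}^{\lfloor\sqrt q\rfloor}B_{p,q}(\Lambda)\,(\pm x)^q\ln^px\;+\;\iota\sum_{j<J}x^{2j-7/4}g_j^\pm(\Lambda x)\;+\;O(x^K)
\end{equation}
as $x\to0^+$, uniformly for $\Lambda x^{1/8}$ in any compact subset of $(0,\infty)$.
\end{prop}

\begin{proof}
By \eqref{ff} and \eqref{rho},
\[
X_\pm=\sum_{\br}e^{i\bk\cdot\br}\,\eta(|\br|/\Lambda)\,\frac{C(\br)}\rho+x^{1/4}\sum_{\br}e^{i\bk\cdot\br}\big(\bar\eta(|\br|/\Lambda)\,\Xi_\pm(\br)-\delta_\pm\big).
\]
In the first sum $R^4x=O(x^{1/2})$. Proposition \ref{p:short} turns this sum into the first term of \eqref{master}, with an error $O(\Lambda^{\nu+2}x^{Q/2}|\ln x|^Q)$.

In the second sum, insert \eqref{long}. The total error is $O(x^{-1}\Lambda^{1-2J})$. We are left with the lattice sums of $e^{i\bk\cdot\br}\varphi_j(\br)$, where
\[
\varphi_j(\br)=x^{2j}\big(\bar\eta(|\br|/\Lambda)\,\Phi_j^\pm(t)-\delta_{j0}\delta_\pm\big)
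\]
is a Schwartz function of $\br\in\mathbb R^2$. By \eqref{symb}, its derivatives of order $l\ge3$ have $L^1$ norm $O(x^{-1}\Lambda^{1-l})$. In the Poisson summation formula, the non-zero frequencies of $\bk+2\pi\mathbb Z^2$ therefore contribute $O(x^{-1}\Lambda^{1-l})$ for every such $l$. The zero frequency occurs only if $\iota=1$, and it contributes $x^{2j-2}g_j^\pm(\Lambda x)$.

All the errors are $O(x^K)$ once $Q$, $J$ and $l$ are large enough.
\end{proof}

\subsection{Existence of the expansion}

We now use the fact that the left-hand side of \eqref{master} does not depend on $\Lambda$. For $\lambda\in\{2,3\}$, let $T_\lambda f(x)=f(x/\lambda)$. On functions of $(\Lambda,x)$, define the commuting operators
\[
T^{\rm in}f(\Lambda,x)=f(\Lambda,x/\lambda),\qquad T^{\rm out}f(\Lambda,x)=f(\lambda\Lambda,x/\lambda).
\]
Both act as $T_\lambda$ on functions of $x$ alone. The operators
\[
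\Pi^{\rm in}=\prod_{q<Q}\big(T^{\rm in}-\lambda^{-q}\big)^{\lfloor\sqrt q\rfloor+1},\qquad \Pi^{\rm out}=\prod_{j<J}\big(T^{\rm out}-\lambda^{7/4-2j}\big)
\]
annihilate the first and the second sum in \eqref{master} respectively. They change $\Lambda x^{1/8}$ only by bounded factors, so they preserve the error term. Taking $K\in\frac12+\mathbb N$ and $\Lambda=x^{-1/8}$, we find
\[
\prod_{q<Q}\big(T_\lambda-\lambda^{-q}\big)^{\lfloor\sqrt q\rfloor+1}\prod_{j<J}\big(T_\lambda-\lambda^{7/4-2j}\big)\,X_\pm=O(x^K),\qquad\lambda=2,3 .
\]
If $\iota=0$, the product over $j$ may be omitted. The numbers $2j-\frac74$ are distinct and are not integers. Lemma \ref{l:rec} thus gives an expansion of $X_\pm$, with error $O(x^K)$, in the functions $x^{2j-7/4}$ and $x^q\ln^px$, $p^2\le q$. Its coefficients do not depend on $K$, by uniqueness of asymptotic expansions.

The same argument applies to $X_++X_-$, for which only even $q$ occur in \eqref{master}, and to $X_+-X_-$, for which only odd $q$ occur. In each case $\Pi^{\rm in}$ needs only the factors of the relevant parity. We conclude that there are constants $A_j^\pm$ and $\tilde b_{p,q}$, the latter common to both signs, such that
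\begin{equation}\label{X}
X_\pm(x)\sim\iota\sum_{j\ge0}A_j^\pm\,x^{2j-7/4}+\sum_{q\ge0}\sum_{p=0}^{\lfloor\sqrt q\rfloor}\tilde b_{p,q}\,(\pm x)^q\ln^px .
\end{equation}
They are real because $\chi(\bk)$ is real.

Multiply \eqref{X} by $\rho$. The ratio $\eps/\tau$ is an even holomorphic function of $\tau$, positive at $0$. So the second sum becomes a series in $\tau^q\ln^p|\tau|$ with $p^2\le q$, again common to both signs. By \eqref{rho}, the first sum becomes
\begin{equation}\label{scal}
2\sqrt2\;s^{-1/2}\,|\tau|^{-7/4}\cdot(1+\tau^2)^{1/8}\,\frac{\tau^2}{2x^2}\sum_{j\ge0}A_j^\pm x^{2j},
\end{equation}
in which the factor after the dot is a series in $\tau^2$. This proves parts (i) and (iii) of Theorem \ref{main}, up to the identity $A_0^\pm=m_\pm$, which is established next.

\subsection{The amplitudes as finite part integrals}

Take $\bk=\mathbf 0$. We fix the sign and drop it from the notation, writing $m_*$, $w_*$, $\delta_*$ for $m_\pm$, $w_\pm$, $\delta_\pm$. Let $\mathscr D$ be the space of linear combinations of the functions $t^c\,\bar t^{\,d}\,\partial^a\bp^{\,b}\T$ with $c,d\in\mathbb Z$ and $a+b\ge1$. By \eqref{symb}, its elements decay exponentially at infinity.

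\begin{prop}\label{p:amp}
\begin{itemize}
\item[(a)] For every $j\ge0$, $A_j=\fp(\Phi_j-\delta_{j0}\delta_*)$. In particular $A_0=m_*$.
\item[(b)] Every $\Phi\in\mathscr D$ has a finite part, and $\fp\partial\Phi=\fp\bp\Phi=0$.
\item[(c)] $\fp t\,\partial\T=\fp\bar t\,\bp\T=-m_*$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Take $Q$ and $J$ large compared with $K$. Subtract \eqref{X} from \eqref{master} and apply $\Pi^{\rm in}$. With $y=\Lambda x$ we obtain
\[
\sum_{j<J}x^{2j-7/4}\,u_j(y)=O(x^K),\qquad u_j=\prod_{q<Q}\big(\lambda^{7/4-2j}\,T_\lambda-\lambda^{-q}\big)^{\lfloor\sqrt q\rfloor+1}(g_j-A_j).
\]
For a given small $y$, this holds uniformly in $x\in[y^{8/7},2y^{8/7}]$. Distinct powers are linearly independent on $[1,2]$, so $u_j(y)=O\big(y^{8(K-2j+7/4)/7}\big)$. Apply Lemma \ref{l:rec} with the exponents $q-2j+\frac74$, and let $K\to\infty$. This shows that
\begin{equation}\label{gj}
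g_j-A_j\in\mathscr N\qquad\text{for every cut-off }\eta .
\end{equation}
Now $g_j(y)$ differs from $\int\bar\eta(|t|/y)(\Phi_j-\delta_{j0}\delta_*)\,\dd^2t$ by $O(y^2)$, which proves (a).

(b) The constant $A_0$ does not depend on $\eta$. Let $\psi\in C_c^\infty(\mathbb C^*)$ be real and radial, and compare \eqref{gj} at $j=0$ for the cut-offs $\eta$ and $\eta+\psi$. We get
\[
\int\psi(t/y)\,\T(t)\,\dd^2t\in\mathscr N .
\]
Since $\T$ is radial, this holds for every $\psi\in C_c^\infty(\mathbb C^*)$. The space $\mathscr N$ is stable under multiplication by integer powers of $y$. Integrating by parts, we deduce that
\begin{equation}\label{test}
\int\psi(t/y)\,\Phi(t)\,\dd^2t\in\mathscr N\qquad\text{for all }\Phi\in\mathscr D .
\end{equation}
By \eqref{test}, the derivative $y\partial_y$ of $\int\bar\eta(|t|/y)\Phi\,\dd^2t$ lies in $\mathscr N$. The integral itself is therefore a constant plus an element of $\mathscr N$. By \eqref{test} again, the constant does not depend on $\eta$. Finally,
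\[
\int\bar\eta(|t|/y)\,\partial\Phi\,\dd^2t=\int\Phi\;\partial\big(\eta(|t|/y)\big)\,\dd^2t\in\mathscr N,
\]
and likewise for $\bp$.

(c) By \eqref{symb} these integrals converge absolutely, and integration by parts produces no boundary term.
\end{proof}

\subsection{The first four amplitudes}\label{ss:first}

\noindent$\bullet$ \emph{Loop equations.}
Let $\mathcal V_l=\sum_je^{l\theta_j}\partial_{\theta_j}$ and let $O$ be a polynomial in the $P_m$. Multiply the integrand of \eqref{br} by $e^{l\theta_j}$, differentiate in $\theta_j$, and sum over $j$. The integral of the result vanishes. We use $\partial_\theta\ln\tanh^2(\theta/2)=2/\sinh\theta$, together with
\[
2P_2+\sum_{i<j}\frac{2(e^{2\theta_i}-e^{2\theta_j})}{\sinh(\theta_i-\theta_j)}=2P_1^2,\qquad
4P_4+\sum_{i<j}\frac{2(e^{4\theta_i}-e^{4\theta_j})}{\sinh(\theta_i-\theta_j)}=4P_1P_3 .
\]
For $l=2$ and $l=4$ this gives
\begin{equation}\label{loop}
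t\,[P_3O]=\big[(2P_1^2+\bar tP_1)\,O+\mathcal V_2O\big],\qquad t\,[P_5O]=\big[(4P_1P_3+\bar tP_3)\,O+\mathcal V_4O\big].
\end{equation}
The mirror identities, with $t\leftrightarrow\bar t$ and $P_m\leftrightarrow P_{-m}$, hold as well. All of them extend to $\mathbb C^*$ by \eqref{spin}.

Put $\Omega=[P_3P_{-3}]$. The mirror of the first identity, with $O=1$, reads $\bar t\,[P_{-3}]=(2\bp^{\,2}-t\bp)\T$. Next take $O=P_{-3}$ in \eqref{loop}, for which $\mathcal V_2O=-3P_{-1}$ and $\mathcal V_4O=-3P_1$. By \eqref{der},
\begin{align}
|t|^2\,\Omega&=(2\partial^2-\bar t\partial)(2\bp^{\,2}-t\bp)\,\T+3\bar t\,\bp\T,\label{Omega}\\
t^2\,[P_5P_{-3}]&=-4t\,\partial\Omega+|t|^2\,\Omega+3t\,\partial\T .\label{P5}
\end{align}
Hence $\Omega\in\mathscr D$, and $w_*=\fp\Omega$ exists. The first term on the right of \eqref{Omega} is the $\partial$-derivative of an element of $\mathscr D$. Proposition \ref{p:amp} therefore yields
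\begin{equation}\label{fps}
\fp|t|^2\Omega=-3m_*,\qquad \fp|t|^2\partial\bp\Omega=w_*,\qquad \fp t^2[P_5P_{-3}]=4w_*-6m_* .
\end{equation}
The mirror function $\bar t^{\,2}[P_{-5}P_3]$ has the same finite part as the last one.

\medskip\noindent$\bullet$ \emph{The coefficients.}
By \eqref{spin}, only the monomials of charge zero in $e^{-V}$ contribute to an integral against a radial cut-off. In \eqref{V}, the terms $\bar tP_3$ and $tP_5$ have charge $-4$, their mirrors have charge $4$, and the terms with coefficient $\alpha_7=O(\q^3)$ have charge $\pm8$. As a formal series, modulo $\q^4$, the angular mean of $\sum_jx^{2j}\Phi_j$ is thus
\[
e^{-\kappa_1\partial\bp}\,\T+\alpha_3^2\,|t|^2(1-\kappa_1\partial\bp)\,\Omega-\kappa_3\,\Omega+\alpha_3\alpha_5\big(t^2[P_5P_{-3}]+\bar t^{\,2}[P_{-5}P_3]\big).
\]
To the order needed,
\[
\alpha_3=\tfrac13\q(1-\q),\qquad\alpha_5=\tfrac15\q^2,\qquad\kappa_1=4\q,\qquad\kappa_3=\tfrac43\q^3 .
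\]
The positive powers of $\partial\bp$ acting on $\T$ have zero finite part. By Proposition \ref{p:amp}(a) and \eqref{fps},
\begin{align*}
\sum_jA_jx^{2j}&=m_*-3\alpha_3^2\,m_*-(\kappa_1\alpha_3^2+\kappa_3)\,w_*+2\alpha_3\alpha_5\,(4w_*-6m_*)+O(\q^4)\\
&=m_*\Big(1-\frac{\q^2}3-\frac{2\q^3}{15}\Big)-\frac{56}{45}\,w_*\,\q^3+O(\q^4).
\end{align*}
From \eqref{tauq} and $x^2=8\q/(1-\q)^2$ we have
\[
\frac{\tau^2}{2x^2}=1+6\q+29\q^2+112\q^3+O(\q^4),\qquad \q=\frac{\tau^2}{16}-\frac{\tau^4}{32}+\frac{21\tau^6}{1024}+O(\tau^8).
\]
Therefore
\[
\frac{\tau^2}{2x^2}\sum_j\frac{A_j}{m_*}\,x^{2j}=1+\frac{3\tau^2}8-\frac{29\tau^4}{384}+\Big(\frac{97}{2560}-\frac{7}{23040}\,\frac{w_*}{m_*}\Big)\tau^6+O(\tau^8).
\]
According to \eqref{scal}, it remains to multiply by
\[
(1+\tau^2)^{1/8}=1+\frac{\tau^2}{8}-\frac{7\tau^4}{128}+\frac{35\tau^6}{1024}+O(\tau^8).
\]
The product is
\[
1+\frac{\tau^2}2-\frac{\tau^4}{12}+\Big(\frac{647}{15360}-\frac7{23040}\,\frac{w_*}{m_*}\Big)\tau^6+O(\tau^8).
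\]
This proves part (ii) and completes the proof of Theorem \ref{main}. \qed

\section{Conclusion}\label{s:concl}

We have proved that the susceptibility of the square lattice Ising model has, to all orders, the critical expansion conjectured in \cite{ONGP}. The proof accounts for each of its features. The exponents $2j-\frac74$ come from the form factor series along rays, and they carry no logarithm because they never meet the integer exponents of the short-distance expansion. The bound $p^2\le q$ comes from the rank of the Pfaffian kernel on the spectral curve. The coefficient of $\tau^4$ is rational, and equal on both sides of the transition, because the loop equation \eqref{Omega} reduces the square of the spin four correction to a total derivative plus a multiple of the scaling function. This agrees with the interpretation proposed in \cite{CHPV}.

Theorem \ref{main} is an asymptotic statement and makes no claim about convergence. We have not evaluated the constants $b_{p,q}$ or $w_\pm$. In particular, the inequality $a_3^+\ne a_3^-$ found in \cite{ONGP} still rests on numerical evidence, although it is now a question about two explicit integrals. The summation argument of Section \ref{s:sum} uses little beyond Propositions \ref{p:short} and \ref{p:long}. It would be natural to establish their analogues for the triangular and honeycomb lattices studied in \cite{CGNP}.

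\appendix
\section{Auxiliary results}

\subsection{The Pfaffian kernel on a line}\label{app:orth}

Consider the indices of type $1$ and $2$ on a horizontal line. The entries $(1,1)$ and $(2,2)$ of the symbol in \eqref{Q} equal $\pm2iv(1-v^2)\sin k_2/\det A$, so they vanish upon integration over $k_2$. The entry $(1,2)$ equals
\[
\frac{(1-v^2)(1-\lambda_1e^{ik_1})(1-\lambda_2e^{ik_1})}{\det A},\qquad \lambda_1=v\,\frac{1-v}{1+v},\quad\lambda_2=v\,\frac{1+v}{1-v}.
\]
The determinant is an affine function of $\cos k_2$. It equals $(1+v)^2|1-\lambda_1e^{ik_1}|^2$ at $k_2=\pi$, and $(1-v)^2|1-\lambda_2e^{ik_1}|^2$ at $k_2=0$. The mean of $1/\det A$ over $k_2$ is the inverse of the geometric mean of these two values, that is, the inverse of the modulus of the numerator above. The restricted kernel thus has an off-diagonal $2\times2$ symbol whose non-zero entries have modulus one, and it is orthogonal. A vertical line is treated in the same way, with the indices $3,4$ and with $k_1,k_2$ exchanged.

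\subsection{Approximate recurrences}

\begin{lemma}\label{l:rec}
Let $\mathcal E\subset\mathbb R$ be finite, let $n_a\ge1$ be integers for $a\in\mathcal E$, and let $K\notin\mathcal E$. Let $f$ be continuous on an interval $(0,x_0]$, and assume that
\[
\prod_{a\in\mathcal E}(T_\lambda-\lambda^{-a})^{n_a}f=O(x^K)\qquad\text{for }\lambda=2\text{ and }\lambda=3 .
\]
Then there are constants $c_{a,p}$ such that
\[
f(x)=\sum_{a\in\mathcal E,\ a<K}\ \sum_{p<n_a}c_{a,p}\,x^a\ln^px+O(x^K).
\]
\end{lemma}

\begin{proof}
Fix $\lambda$. We first prove the expansion with each $c_{a,p}$ replaced by a continuous function $\pi_{a,p}^{(\lambda)}$ invariant under $T_\lambda$.

For a single factor, $g=x^{-a}f$ satisfies $g(x/\lambda)-g(x)=O(x^{K-a})$. If $a<K$, then $g(x\lambda^{-l})$ converges uniformly as $l\to\infty$ to an invariant function $\pi$, and $g=\pi+O(x^{K-a})$. If $a>K$, summing the increments between $x$ and a fixed scale gives $g=O(x^{K-a})$.

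For several factors we argue by induction. Let $\mathscr V$ be the space of sums $\sum_{a\in\mathcal E}\sum_{p<n_a}\pi_{a,p}\,x^a\ln^px$ with continuous invariant coefficients. Choose $a\in\mathcal E$, and let $\mathscr V'$ be the same space with $n_a$ lowered by one. By the induction hypothesis, $(T_\lambda-\lambda^{-a})f$ lies in $\mathscr V'$ up to $O(x^K)$. The operator $T_\lambda-\lambda^{-a}$ maps $\mathscr V$ onto $\mathscr V'$, as its action is triangular in $p$. Subtracting a preimage from $f$ brings us back to a single factor. Terms with $a>K$ are absorbed in the error.

Now compare the expansions for $\lambda=2$ and $\lambda=3$. Suppose that $\pi_{a,p}^{(2)}-\pi_{a,p}^{(3)}$ is not identically zero for some $a<K$. Take the least such $a$, and then the largest $p$. This difference tends to zero as $x\to0$. It is also an almost periodic function of $\ln x$, so it vanishes, which is a contradiction. Each coefficient therefore has both periods $\ln2$ and $\ln3$ in $\ln x$. Being continuous, it is constant.
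\end{proof}

\end{document}
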